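\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb P}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\HSC}{\operatorname{HSC}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\hX}{\widehat X}

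\title{Positive Holomorphic Sectional Curvature Is Not Preserved by Blowing Up a Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32Q15; Secondary 14M25, 32U05, 53C55}
\keywords{Positive holomorphic sectional curvature, blow-ups, toric manifolds, plurisubharmonic functions}

\begin{document}

\begin{abstract}
Yau asked whether a blow-up of a projective manifold with a K\"ahler metric of positive holomorphic sectional curvature, $\HSC>0$, again has such a metric. By recent work of S.~Zhang, this is true for surfaces and for iterated point blow-ups of toric manifolds.

We show that the answer is negative in general, even when the centre is a point. There is a rational projective eightfold with $\HSC>0$ whose blow-up at one point has no K\"ahler metric with $\HSC>0$, in any K\"ahler class.

The proof has two parts. We first construct metrics with $\HSC>0$ on certain models of $(\CP^2)^4/(\Z/3)^2$ with very narrow nef cones. We then show that such metrics on iterated blow-ups of these models would be asymptotically toric, and that this contradicts the three circle theorem.
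\end{abstract}

\maketitle
\markboth{POSITIVE HOLOMORPHIC SECTIONAL CURVATURE AND BLOW-UPS}{POSITIVE HOLOMORPHIC SECTIONAL CURVATURE AND BLOW-UPS}
\tableofcontents

\section{Introduction}

A K\"ahler manifold $(X,J,\w)$ has positive holomorphic sectional curvature, written $\HSC>0$, if $R(V,JV,JV,V)>0$ for all tangent vectors $V\neq0$. Hitchin \cite{Hit} showed that compact surfaces with this property are rational, and that the Hirzebruch surfaces have it. The relation with birational geometry in all dimensions is the subject of a problem of Yau, which we paraphrase.

\begin{problem}[{\cite[Problem 67]{Yau}}]\label{prob}
\begin{enumerate}
\item Is a compact K\"ahler manifold with $\HSC>0$ projective and unirational?
\item Is the existence of a K\"ahler metric with $\HSC>0$ preserved by blowing up a subvariety?
\end{enumerate}
\end{problem}

On the first question, Heier--Wong \cite{HW} and Yang \cite{Yang} proved that such manifolds are projective and rationally connected. The evidence on the second question has been positive. Zhang \cite{Zhang} proved that all iterated point blow-ups of projective toric manifolds have $\HSC>0$, which answers it affirmatively for surfaces. The analogous question for positive scalar curvature has an affirmative answer, by Hitchin \cite{Hit} and Brown \cite{Brown} for points and by Miao--Yang \cite{MY} for submanifolds.

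\subsection{Main results}

We answer the second question in the negative.

\begin{theorem}\label{main}
There exist a rational projective manifold $X$ of dimension $8$ and a point $p\in X$ such that $X$ admits a K\"ahler metric with $\HSC>0$, while $\operatorname{Bl}_pX$ admits none.
\end{theorem}

We deduce it from the following statement, which is to be compared with Zhang's theorem on toric manifolds.

\begin{theorem}\label{main2}
There are an action of $(\Z/3)^2$ on $(\CP^2)^4$ and a smooth projective model $X_0$ of the quotient such that:
\begin{enumerate}
\item $X_0$ is rational and admits a K\"ahler metric with $\HSC>0$;
\item some manifold obtained from $X_0$ by finitely many blow-ups at points admits no K\"ahler metric with $\HSC>0$.
\end{enumerate}
\end{theorem}

By Berger's averaging formula, $\HSC>0$ implies positive scalar curvature, and the latter survives point blow-ups \cite{Hit}. So our obstruction is detected neither by birational geometry nor by scalar curvature.

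\begin{corollary}\label{cor}
There is a rational projective manifold which has a K\"ahler metric of positive scalar curvature, but no K\"ahler metric with $\HSC>0$.
\end{corollary}

\subsection{The strategy}

After many blow-ups over a point, there is a point $p$ at which all functions coming from the original manifold are constant to high order. By Liu's three circle theorem \cite{Liu}, under $\HSC\geq0$ a bounded holomorphic function on a ball centred at $p$ with this property is almost constant on a smaller ball. We apply this to the logarithm of a character of an algebraic torus. On a toric manifold no contradiction arises, because automorphisms can push the blown-up point into a corner of the moment polytope. This is the degeneration used in \cite{Zhang}. We prevent it by dividing by a finite group which identifies the two ends of an edge. Most of the work goes into excluding every other way in which the metrics could degenerate.

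In Section \ref{sec:fans} we construct toric manifolds all of whose invariant nef polytopes are close to one irrational polytope. In Section \ref{sec:exist} we put metrics with $\HSC>0$ on resolutions of their quotients. Section \ref{sec:psh} contains estimates for $\w$-plurisubharmonic ($\w$-psh) functions under $\HSC\geq0$ which depend only on the dimension. In Section \ref{sec:deg} we assume that the iterated blow-ups have $\HSC>0$. The narrow nef cone makes the total scalar curvature small, and convexity of the K-energy then makes the potentials asymptotically torus-invariant. We study the limiting convex function and find a ball of definite size to which the three circle theorem applies.

\subsection{Further discussions}

The dimension $8$ comes from the group. We need a free action on a torus whose linear part has no invariant line, and we use the action underlying an eight-dimensional flat manifold with holonomy $(\Z/3)^2$ and $b_1=0$ (cf.\ \cite{HS}). We do not know the smallest dimension of a counterexample; by \cite{Zhang} it is at least $3$. Our argument does not identify the step of the sequence of blow-ups at which positivity is lost. It says nothing about the unirationality question in Problem \ref{prob}.

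\section{Toric manifolds with narrow nef cones}\label{sec:fans}

We refer to \cite{CLS} for toric geometry, but use outer normals. A torus-invariant $\Q$-divisor is a function $h$ which is linear on each cone of the fan. It is nef when $h$ is convex. Its polytope is then defined by
\[
\ell_n(\mu):=h(n)-\pr n\mu\geq0,
\]
where $n$ runs over the primitive generators of the rays, and its vertices are the gradients of $h$ on the maximal cones. The toric divisor of $n$ is denoted by $D_n$. Star subdivisions preserve projectivity.

\subsection{The group and the polytope}\label{ss:group}

Let $\Gamma\simeq(\Z/3)^2$ be the subgroup of $\mathrm{PGL}_3(\C)$ generated by the cyclic permutation of the coordinates and by $t=\operatorname{diag}(1,\zeta,\zeta^2)$, where $\zeta=e^{2\pi i/3}$. Let $\Gamma_1,\dots,\Gamma_4$ be its subgroups of order $3$. The normalizer of $\Gamma$, the Hessian group, acts on $\Gamma$ through $\mathrm{SL}_2(\mathbb F_3)$. So it contains elements $g_j$ with $g_j\Gamma_jg_j^{-1}=\langle t\rangle$. Let $\gamma\in\Gamma$ act on the $j$-th factor of $(\CP^2)^4$ by $g_j\gamma g_j^{-1}$.

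Each nontrivial element translates one factor, so $\Gamma$ acts freely on the open torus $T=(\C^*)^8$. The quotient is rational. Indeed, the action is conjugate to the diagonal one, so the generic fibre of $(\CP^2)^4/\Gamma\to\CP^2/\Gamma$ is a product of Severi--Brauer surfaces with a rational point. The base is rational by Castelnuovo's theorem.

Let $N=\bigoplus N_j$ and $V=\bigoplus V_j$ be the real spaces of cocharacters and characters of $T$, with invariant Euclidean norms. The group acts on the plane $V_j$ by rotations, with kernel $\Gamma_j$. Thus $V_j$ is the fixed space of $\Gamma_j$, and every proper invariant subspace of $V$ has codimension at least $2$.

Let $\Delta_j\subset V_j$ be the triangle $\{\pr{n_e}\cdot\leq1\}$, where the $n_e$ generate the fan of $\CP^2$ and are indexed by the edges. For $a\in\R_{>0}^4$ put
\[
P_a=\operatorname{conv}(a_1\Delta_1\cup\dots\cup a_4\Delta_4),\qquad P_*=P_{(\sqrt2,1,1,1)}.
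\]
The faces of $P_a$ are the joins of proper, possibly empty, faces of the four triangles. We call the twelve edges $e$ of the triangles the \emph{main edges}, and write $\lambda_e$ for a primitive character parallel to $e$. The facet normals of $P_a$ are the vectors $\sum n_{e_j}/a_j$. Hence \emph{no facet of $P_*$ has a rational normal direction}.

If main edges $e,e'$ meet at a vertex $v$, put $n_v=n_e+n_{e'}$ and
\[
C_v=\cone\bigl(n_e,\ n_{e'},\ 3n_v+n_f\bigr),
\]
where $f$ runs over the edges of the other three triangles. The affine toric variety of $C_v$ is the cone over $\CP^1\times(\CP^2)^3$, polarized by $\mathcal O(1,9,9,9)$. The star subdivision at $n_v$ gives the total space of the dual line bundle, which is smooth.

\subsection{Construction of the fans}

Smooth toric varieties with unusually small nef cones were constructed in \cite{FP,FS}. We need the following quantitative version.

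\begin{proposition}\label{fans}
There are smooth projective $\Gamma$-invariant fans $\Sigma_k$, $k\geq1$, with the following properties.
\begin{enumerate}
\item[(a)] $\Sigma_k$ is the star subdivision at the $n_v$ of a projective invariant fan $\Sigma_k'$ containing all the $C_v$. It has four free orbits of \emph{marked rays}, three rays for each main edge $e$. These three are orthogonal to $\lambda_e$, and their directions converge to vectors whose maximum on $P_*$ is attained exactly on $e$.
\end{enumerate}
Moreover, every nonzero $\Gamma$-invariant nef toric $\Q$-divisor on $\Sigma_k$ has a positive rational multiple whose polytope $P_k$ satisfies the following, uniformly in the divisor.
\begin{enumerate}
\item[(b)] $P_k\to P_*$ as $k\to\infty$.
\item[(c)] Each relative interior point of a main edge $e$ has a neighbourhood $U$ such that $(P_k+\R\lambda_e)\cap U\subset P_k$ for large $k$.
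\item[(d)] Let $\delta_v$ be the diameter of the face $\{\ell_{n_v}=0\}$ of $P_k$. Then $k\delta_v\to0$. If $m\in P_k$ and $\ell_{n_v}(m)\leq k\delta_v$, then $\ell_n(m)\geq1$ for every marked ray $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $k$. All choices below are rational and $\Gamma$-equivariant.

\emph{Step 1: the special vertices.} Take $a$ close to $(\sqrt2,1,1,1)$, and $0<\delta'\ll\delta\ll1$, depending on $k$. Let $h_a$ be the support function of $P_a$. Cut $P_a$ by the inequalities
\begin{align*}
\pr n\mu&\leq(1-\delta)h_a(n) &&\text{for } n=n_e\text{ and }n=3n_v+n_f,\\
\pr n\mu&\leq(1-\delta)h_a(n)+\delta' &&\text{for } n=2n_v+n_f.
\end{align*}
The normal fan of the resulting polytope $Q_1$ refines that of $P_a$. Its vertices form twelve small \emph{clusters}, one near each vertex $v$ of $P_a$. The vectors $2n_v+n_f$ and $3n_v+n_f$ are interior to the normal cone of $v$. Hence $v_\delta=(1-\delta)v$ is a vertex of $Q_1$ with normal cone $C_v$. We call these vertices \emph{special}, and the others \emph{ordinary}.

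With $\ell=\pr{n_v}{v_\delta-\mu}$, the inequalities involving $f$ read $\pr{n_f}\mu\leq\min(3\ell,2\ell+\delta')$. So the edges at $v_\delta$ have length $O(\delta')$.

\emph{Step 2: a rigid polytope.} Let $\tau_e$ be the normal cone of the main edge $e$ in $P_a$, and let $\Pi$ be the union of all $\tau_e$ and $C_v$. It contains the planes $N_j$, so the cones of $Q_1$ not contained in $\Pi$ have trivial stabilizers. The cone $C_v$ meets the boundary of the normal cone of $v$ only in two rays, and any two vertices in different triangles are joined by an edge of $P_a$. It follows that $N\setminus\Pi$ is connected, and that every ray of the fan lies in its closure.

Star subdivide all cones not contained in $\Pi$, in order of decreasing dimension, by truncating the corresponding faces very slightly. Let $\mathcal A$ be the set of facets of the new polytope with normal outside $\Pi$. By the last paragraph, $\mathcal A$ is connected through ridges, and every facet meets a member of $\mathcal A$. No member contains a special vertex, and none meets the clusters at both ends of a main edge.

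Now erect a very low pyramid on each member of $\mathcal A$, with apex close to one of its vertices. Call the result $Q$. Its vertices still form twelve small clusters, and $\Gamma$ permutes the ordinary ones freely. The faces with normals in $\tau_e$ are unchanged, and
\begin{equation}\label{parallel}
\text{a facet of $Q$ meeting the clusters at both ends of $e$ is parallel to $e$.}
\end{equation}

We claim that if an invariant convex function $h$ is linear on the normal cones of all ordinary vertices, then $h=ch_Q$ on these cones for some $c\geq0$. This is the standard argument for indecomposability \cite{McM}. Let $\mu_y$ be the gradient of $h$ on the cone of $y$. Along an edge, $\mu_y-\mu_{y'}$ is a nonnegative multiple of $y-y'$, and the multiples agree on any triangle of edges. So they agree on each pyramid, and then on all the pyramids, since $\mathcal A$ is connected. Thus $\mu_y=cy+\mu_0$ for all vertices $y$ of pyramids, and $\mu_0=0$ by invariance. Every facet of $Q$ contains such a vertex, so $h=ch_Q$ on all rays. This proves the claim.

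\emph{Step 3: the subdivision.} Let $y$ be an ordinary vertex in the cluster of $v$, with normal cone $\sigma$. The function $n_v$ increases along some edge $[y,y']$, so $y'$ is in the same cluster. Let $\tau_0$ be the facet of $\sigma$ dual to this edge, and fix $c_0$ in its relative interior. For each other facet $\tau$ of $\sigma$, fix a lattice point $w_\tau$ in the interior of $\cone(\tau,c_0)$, at lattice distance one from the span of $\tau$.

Star subdivide $\sigma$ at an interior point $c_1$ close to $c_0$, and then at the $w_\tau$. We call the cones $\cone(\tau,w_\tau)$ \emph{protected}. Consider the following segments:
\begin{itemize}
\item for each ray $n$ of $\tau_0$, a segment in $\tau_0$ from $n$ through $c_0$ and slightly beyond;
\item for each other ray $n$ of $\sigma$, the segment $[n,c_1]$.
\end{itemize}
Each such segment $[\alpha,\beta]$ lies in a proper face of an unprotected maximal cone inside $\sigma$. Star subdivide that cone at an interior primitive vector $\alpha'$ of direction close to $\alpha$. Then star subdivide a maximal cone containing $\alpha'$ and $\beta$ at an interior vector $\beta'$ of direction close to $\beta$, chosen so that $\cone(\alpha',\beta')$ is smooth. This is possible because the vectors that are primitive modulo $\alpha'$ have dense directions. These operations destroy no proper face, so we may perform them for one segment after another.

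Next we choose the marked rays. For $f$ in another triangle than $e$, the vector $n^0=2n_e+n_f$ is in the relative interior of $\tau_e$. The polytope $Q_1$ contains the points obtained by moving the midpoint of $(1-\delta)e$ a distance $c\delta$ in the plane of $f$, with $c>0$ absolute. Hence $h_Q(n^0)-\pr{n^0}{v_\delta}\geq c'\delta$ for all $v$. Take a long primitive vector $n$, of direction very close to $n^0$, in the relative interior of a wall of $Q$ contained in $\tau_e$. We can arrange that
\begin{equation}\label{marked}
h_Q(n)-\pr nm\geq2\quad\text{for all $m$ within distance $k^2\delta'$ of a special vertex.}
\end{equation}
This choice depends only on $Q$. Do this for one edge of each triangle, and star subdivide at the orbits of these four vectors. This only splits some protected cones into cones with the same apex $w_\tau$, which we still call protected.

Finally, away from the fixed points of the $C_v$, apply the functorial resolution of singularities \cite[Theorem 3.36]{Kol}. It is projective, is an isomorphism over the smooth locus, and commutes with smooth morphisms. So it is toric and $\Gamma$-equivariant, and it keeps the smooth cones $\cone(\alpha',\beta')$. The chart of a protected cone is a product with $\C$, so every maximal cone inside it still contains $w_\tau$. The result is $\Sigma_k'$, and (a) holds.

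\emph{Step 4: the nef cone.} Let the approximations in Step 3 become exact, with $Q$, the $w_\tau$ and the marked rays fixed. Let $h_i$ be nonzero invariant nef divisors on the corresponding smooth fans. They are nonnegative by invariance. After scaling and passing to a subsequence, they converge to a nonzero convex function $h$, which is linear on all the limiting segments.

We show that $h$ is linear on $\sigma$. Since $c_0$ is interior to the segments of the first kind, any subgradient of $h$ at $c_0$ equals $h$ on $\tau_0$. For a ray $n\notin\tau_0$ of $\sigma$, let $g_n$ be a subgradient at the midpoint of $[n,c_0]$. It equals $h$ on that segment, hence also on $\tau_0$. For two such rays, $g_n-g_{n'}$ vanishes on $\tau_0$, is nonnegative at $n$, and is nonpositive at $n'$. So $g_n=g_{n'}$. This linear minorant of $h$ equals $h$ on all rays of $\sigma$, hence on $\sigma$. By Step 2 we may rescale so that $h=h_Q$ on the ordinary cones. Then $h\leq h_Q$ everywhere.

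Now we locate the gradients of $h_i$. On cones containing $w_\tau$ they converge to $y$, because $w_\tau$ is interior to $\sigma$. Let $g$ be a limit of gradients on arbitrary cones inside $\sigma$, and let $\pr\xi{y-y'}>0$. A generic half-line of direction $\xi$ starting in $\sigma$ either leaves $\sigma$ through a protected cone, or stays in $\sigma$, in which case $\xi\in\sigma$. In both cases convexity gives $\pr\xi g\leq\pr\xi y$. As $g\in Q$, it follows that $g\in[y,y']$.

In particular, on the cones adjacent to $C_v$ along a wall, the limit gradients lie on the edges at $v_\delta$. The same half-line argument shows that limits of gradients inside $C_v$ are within $O(\delta')$ of $v_\delta$.

So, for sufficiently good approximations, the gradient on each maximal cone is close to the cluster of the vertex of $Q$ whose normal cone contains it. This gives (b). Also $\delta_v=O(\delta')$, and the points $m$ in (d) are within $O(k\delta')$ of $v_\delta$. Thus (d) follows from \eqref{marked}, after discarding finitely many $k$.

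If a face $\{\ell_n=0\}$ has vertices near both ends of $e$, then $\pr n{\lambda_e}=0$ by \eqref{parallel}. So the faces with $\pr n{\lambda_e}\ne0$ avoid a fixed ball around any given interior point of $e$. In that ball, $P_k$ is defined by inequalities invariant under $\R\lambda_e$. This is (c).
\end{proof}

\section{Positive holomorphic sectional curvature on the quotients}\label{sec:exist}

Let $Y_k\to Y_k'$ be the toric varieties of $\Sigma_k$ and $\Sigma_k'$. A point of $Y_k$ fixed by $\Gamma_j$ lies in the orbit of a cone contained in $N_j$. These cones form the fan of $\CP^2$ blown up at the three coordinate points, on which $t$ fixes only the six torus-fixed points. On the other three tori $\Gamma_j$ has finitely many fixed points. So only finitely many points of $Y_k$ have nontrivial stabilizer. We call them the \emph{fixed points}. They lie in the orbits of the cones $\cone(n_e,n_v)$.

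\begin{theorem}\label{exist}
There is a projective resolution $X_k\to Y_k/\Gamma$ which admits a K\"ahler metric with $\HSC>0$. It is an isomorphism away from the images of the fixed points, and its local models over these points do not depend on $k$.
\end{theorem}

We describe toric metrics by symplectic potentials $u$ \cite{Gui,Abr}, omitting the customary factor $\frac12$. The curvature $R(\xi,\bar\xi,\xi,\bar\xi)$ is a positive multiple of
\[
u''''(\xi,\bar\xi,\xi,\bar\xi)-2\,|u'''(\xi,\bar\xi,\cdot)|^2_{u''}=\min_{w\in V}q_u(\xi,w),\qquad \xi\in V\otimes\C,
\]
where
\[
q_u(\xi,w)=u''''(\xi,\bar\xi,\xi,\bar\xi)+4u'''(\xi,\bar\xi,w)+2u''(w,w).
\]
This follows from $R_{i\bar jk\bar l}=-\phi_{ijkl}+\phi^{pq}\phi_{ikp}\phi_{jlq}$ by Legendre transform. The form $q_u$ is linear in $u$. For an affine function $\ell>0$,
\begin{equation}\label{square}
q_{\ell\log\ell}(\xi,w)=\frac2\ell\Bigl(\frac{|d\ell(\xi)|^2}{\ell}-d\ell(w)\Bigr)^2.
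\end{equation}
The first case of the next lemma recovers Zhang's positivity theorem for Guillemin metrics \cite{Zhang}.

\begin{lemma}\label{toricpos}
Let $u=\sum c_i\ell_i\log\ell_i$, with $c_i>0$ and with the $d\ell_i$ spanning $N$. Assume that, for some numbers $\alpha_i>0$, either $\sum\alpha_id\ell_i=0$, or $\sum\alpha_id\ell_i=d\ell_1=d\ell_2$ with $\ell_1\neq\ell_2$. Then on any bounded subset of $\{\text{all }\ell_i>0\}$,
\[
q_u(\xi,w)\geq c\bigl(u''(\xi,\bar\xi)^2+|w|^2\bigr)\quad\text{for some }c>0.
\]
\end{lemma}

\begin{proof}
By homogeneity assume $q_u\leq1$. Put $\beta_i=|d\ell_i(\xi)|^2/\ell_i\geq0$. By \eqref{square}, $\beta_i=d\ell_i(w)+O(1)$. In the second case, $\ell_1\beta_1=\ell_2\beta_2$ gives $d\ell_1(w)=O(1)$. In both cases $\sum\alpha_i\beta_i=O(1)$. So all the $\beta_i$ and $d\ell_i(w)$ are bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $v\in V_j$, and let $W$ be the affine toric variety of $C_v$. Let $u_C=\sum\ell_i\log\ell_i$ be the sum over the facets of its moment cone, and let $\ell_0$ be the linear function given by $n_v$. Put
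\[
\psi(s)=(s+1)\log(s+1)+(s+2)\log(s+2),
\]
and fix a cut-off function $\chi$ with $\chi=1$ on $s\leq1$ and $\chi=0$ on $s\geq2$.

The metric of $u_C$ is a K\"ahler reduction of $\C^2\times(\C^3)^3$, and $\ell_0$ generates the rotation of the cone. Hence the metrics $u_C+A\psi(\ell_0)$, $A>0$, are invariant under the compact connected group $K$ of automorphisms of $W$ induced by $\mathrm U(2)\times\mathrm U(3)^3$. The cyclic group $\Gamma_j$ lies in $K$, and so in some maximal torus of $K$. This gives $W$ a \emph{second} toric structure, $K$-conjugate to the first, in which $\Gamma_j$ is a subgroup of the torus.

\emph{The inner metric.} For the second structure, fix a projective toric resolution $B\to W/\Gamma_j$ by first subdividing at $n_v$ and then resolving the isolated quotient singularities. Choose a polyhedron for $B$, obtained by cutting the moment cone by inequalities $\ell_a'\geq0$ which are strict for $\ell_0\geq\frac12$. Put
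\[
u_{\rm in}=u_C+A\psi(\ell_0)+\chi(\ell_0)\sum_a\ell_a'\log\ell_a'.
\]
On $\{\ell_0\leq1\}$, Lemma \ref{toricpos} gives $\HSC>0$, including over the boundary of the polyhedron. On $\{1\leq\ell_0\leq3\}$, put $\beta=|d\ell_0(\xi)|+|d\ell_0(w)|^{1/2}$ and $\rho=|\xi|+|w|^{1/2}$. The terms of $q_{u_{\rm in}}$ involving derivatives of $\chi$ are $O(\beta\rho^3)$, and $q_{\psi(\ell_0)}\geq c\beta^4$. Therefore
\[
q_{u_{\rm in}}\geq c\bigl(u_C''(\xi,\bar\xi)^2+\rho^4\bigr)+c(A-1)\beta^4-C\beta\rho^3.
\]
We fix $A$ so large that $u_{\rm in}$ is strictly convex and has $\HSC>0$ on $\{\ell_0\leq3\}$.

\emph{The outer metric.} Take an invariant ample polytope of $Y_k'$. Near the vertex with normal cone $C_v$ it is the moment cone above; write $\ell_v$ for the corresponding function $\ell_0$. For small $\e>0$ put
\[
u_{\rm out}=\sum_{\text{facets}}\ell\log\ell+\sum_vA\e\,\psi(\ell_v/\e).
\]
By Lemma \ref{toricpos} this has $\HSC>0$ on the smooth locus. Near the vertex it equals $u_C+A\e\psi(\ell_v/\e)+f$, where the derivatives of $f$ of orders $2$ to $4$ are bounded independently of $\e$. Let $f_1$ be the affine Taylor polynomial of $f$ at the vertex, and replace $f$ by $f-\chi(\ell_v/3\e)(f-f_1)$.

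After dilation by $1/\e$, the new potential on $\{\ell_0\leq6\}$ is $u_C+A\psi(\ell_0)$, plus an affine function, plus an error which is $O(\e)$ in $C^4$ and vanishes on $\{\ell_0\leq3\}$. By Lemma \ref{toricpos}, positivity persists for small $\e$. The affine function corresponds to a torus translation commuting with $\Gamma_j$.

The outer metric is $\Gamma$-invariant. On the shell $\{2\leq\ell_0\leq3\}$, it and the rescaled inner metric are the same $K$-invariant metric. Gluing a copy of $B$ into $Y_k'/\Gamma$ at each of its four singular points gives $X_k$. It is K\"ahler and Moishezon, hence projective.
\end{proof}

\section{Plurisubharmonic functions under $\HSC\geq0$}\label{sec:psh}

In this section $(X,\w)$ is a K\"ahler manifold of dimension $m$ with $\HSC\geq0$. The constants $C,c>0$ depend only on $m$. We write $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\w_w=\w+dd^cw$, and refer to \cite{GZ} for standard pluripotential theory.

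\subsection{Two maximum principles}

Parts (1) and (2) below are forms of Liu's three circle theorem \cite{Liu}. Part (3) is modelled on the reflection coupling of Brownian motions \cite{Ken}.

\begin{lemma}\label{max}
\begin{enumerate}
\item If $b\leq0$ is $\w$-psh near a compact ball $\bar B(o,2r)$ and $0<\rho\leq r$, then
\[
\sup_{\bar B(o,\rho)}b\geq C\log(2r/\rho)\Bigl(\sup_{\bar B(o,r)}b-r^2\Bigr).
\]
\item If $g$ is holomorphic near a compact ball $\bar B(o,r)$, $|g|\leq1$, and $g$ vanishes to order $M$ at $o$, then $|g|\leq(d(o,\cdot)/r)^M$.
\item There is $C_0$ with the following property. Let $a,b\leq0$ be $\w$-psh, $d(p,q)\leq r$ and $a(p)+b(q)\geq-r^2$. If the closed $2r$-neighbourhood of $\{a\geq-C_0r^2\}$ is compact, then $\sup(a+b)\geq-C_0r^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a minimizing geodesic of length $\ell>0$. At its ends take holomorphic discs $p(\zeta)$, $q(\zeta)$, geodesic to second order at $0$, whose real direction is the velocity of the geodesic. The second variation formula and $\HSC\geq0$ give
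\begin{equation}\label{second}
d\bigl(p(\zeta_0),q(\zeta_1)\bigr)\leq|\ell+\zeta_1-\zeta_0|+o(|\zeta_0|^2+|\zeta_1|^2).
\end{equation}
The mean of an $\w$-psh function over a small circle in either disc is at least its value at the centre minus $A_0|\zeta|^2$, with $A_0$ absolute. Fix $A>A_0$.

(1) Let $q\in\bar B(o,r)\setminus\bar B(o,\rho)$ with $b(q)>-\infty$, and put $\beta=(|b(q)|+8Ar^2)/\log2$. The function $g(d)=Ad^2-\beta\log d$ decreases on $(0,2r]$. By \eqref{second} with $\zeta_0=0$, small circle means of $b+g(d(o,\cdot))$ exceed the value at the centre. So its maximum on $\{\rho\leq d\leq2r\}$ is attained on the boundary. Its values on the outer sphere are less than its value at $q$. Comparing the inner sphere with $q$ gives (1).

(2) Apply the same argument to $\log|g|-(M-\e)\log d+\e d^2$, and let $\e\to0$.

(3) Maximize $a(p')+b(q')+Ad^2-(4A+2)rd$ over the pairs with $d=d(p',q')\leq2r$. Put $C_0=4A+3$. The value at $(p,q)$ is at least $-C_0r^2$, so the maximum is attained. The values with $d=2r$ are at most $-(C_0+1)r^2$. If $0<d<2r$, take $\zeta_1=\zeta$ and $\zeta_0=-\bar\zeta$ in \eqref{second}; again small circle means exceed the value at the centre. So the maximum lies on the diagonal.
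\end{proof}

From now on $X$ is compact. Let $0<t\leq1$, and let $a,b\leq0$ be $\w$-psh with $a(p)\geq-tr^2$, $b(q)\geq-r^2$ and $d(p,q)\leq r$. Apply (1) to $b$ at $p$ with $\rho=\sqrt t\,r$, and then (3) to $a$ and $tb$. We get
\begin{equation}\label{weighted}
\sup(a+tb)\geq-Ct\log(2/t)\,r^2.
\end{equation}

\subsection{Volume estimates}

Let $\Vol$ be the volume, normalized to total mass one. If $f$ is a minimum of two smooth functions, its $\w$-psh envelope $P(f)$ has bounded Laplacian \cite[Theorem 2.5]{DR}. Its Monge--Amp\`ere measure is carried by the contact set. There it agrees almost everywhere with that of the smooth function being touched.

\begin{lemma}\label{vol}
\begin{enumerate}
\item $\Vol B(o,2r)\leq C\Vol B(o,r)$.
\item There is an $\w$-psh function $w\leq0$ which vanishes at a point of $B(o,r)$ and equals $-cr^2$ outside $B(o,r)$.
\item For every $\w$-psh function $b$ and all $K,\rho>0$,
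\[
\Vol\{b\geq\sup b-K\}\geq\inf_q\Vol B(q,\rho)-Ce^{-cK/\rho^2}.
\]
\item The Lelong numbers of $\w$-psh functions are at most $C(\diam X)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an inequality of Chern--Levine--Nirenberg type. Let $w$ be $\w$-psh with bounded Laplacian and $0\leq w\leq\delta$. Let $0\leq\chi\leq1$ be $(C/r)$-Lipschitz, and put
\[
\Theta=\w^{m-1-j}\wedge\w_w^j,\qquad I=\int_{\operatorname{supp}\chi}\w\wedge\Theta,\qquad J=\int\chi^2dw\wedge d^cw\wedge\Theta.
\]
Integration by parts gives $J\leq\delta I+C\delta r^{-1}\sqrt{IJ}$. Hence
\begin{equation}\label{CLN}
\Bigl|\int\chi^2dd^cw\wedge\Theta\Bigr|\leq Cr^{-1}\sqrt{IJ}\leq C\Bigl(\frac{\sqrt\delta}r+\frac\delta{r^2}\Bigr)I.
\end{equation}
Iterate this over nested balls. If $\operatorname{osc}w\leq Ar^2$, we find $\int_{B(o,r/2)}\w^{m-j}\wedge\w_w^j\leq C_A\int_{B(o,r)}\w^m$ for all $j$.

(1) Let $w=P(f)$, where $f$ is smooth with values in $[-Ar^2,0]$, equals $-Ar^2$ on $\bar B(o,r/4)$, and vanishes outside $B(o,r/2)$. For $A$ large, Lemma \ref{max}(1) shows that $w<0$ on $B(o,2r)$. The measures $\w_w^m$ and $\w^m$ have the same mass and agree on $\{w=0\}$. So
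\[
\int_{B(o,2r)}\w^m\leq\int_{\{w<0\}}\w_w^m\leq\int_{B(o,r/2)}\w_w^m\leq C\int_{B(o,r)}\w^m.
\]

(2) Let $w=P(f)$, where $f$ has values in $[-cr^2,0]$, vanishes on $B(o,r/2)$, and equals $-cr^2$ outside $B(o,r)$. For small $c$, \eqref{CLN} and (1) show that $\w_w^m$ has positive mass on $B(o,r/2)$. So the contact set meets this ball.

(3) By decreasing approximation, assume that $b$ is smooth with $\sup b=b(q)=0$. Let $0<t\leq1$ and $w=P(f)$, where $f$ has values in $[-tK,0]$, equals $-tK$ on $\{b\geq-K/4\}$, and vanishes on $\{b\leq-K/2\}$. The function
\[
\chi=1+\tfrac2K\bigl(\max(b,-K)-\max(b,-K/2)\bigr)
\]
is $1$ on $\{b\geq-K/2\}$ and $0$ on $\{b\leq-K\}$. Its $dd^c$ is a difference of closed positive currents in the class $\frac2K[\w]$. Integration by parts gives $|\int\chi(\w_w^m-\w^m)|\leq Ct\int\w^m$. As in (1), it follows that
\[
\Vol\{w<0\}\leq\Vol\{b\geq-K\}+Ct.
\]
If the right side is less than $\Vol B(q,\rho)$, then $w$ vanishes somewhere in this ball. Since $w+tb\leq-tK/4$, \eqref{weighted} gives $K\leq C\rho^2\log(2/t)$. This is false for $t=2e^{-cK/\rho^2}$ with $c$ small. If this value of $t$ exceeds $1$, there is nothing to prove.

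(4) Let $\sup b=0$, and let $\nu$ be the Lelong number at $q$. Take a smooth $\w$-psh function $a\leq0$ with a unique, nondegenerate maximum $a(q)=0$. Then $\sup(a+tb)\leq\nu t\log t+O(t)$ as $t\to0$. Compare with \eqref{weighted}.
\end{proof}

If $\diam X=1$, then (1) implies in the usual way that
\begin{equation}\label{balls}
cr^{C}\leq\Vol B(q,r)\leq Cr^{c}\qquad(0<r\leq1).
\end{equation}

\section{Degeneration of metrics on iterated blow-ups}\label{sec:deg}

For one marked ray $n$ in each orbit, take the identity element of the open orbit of $D_n$. The $\Gamma$-translates of these four points are the \emph{marked points} of $Y_k$. At the three marked points belonging to a main edge $e$, the character $z^{\lambda_e}$ is a unit and $z^{3\lambda_e}=1$.

Blow up the four images of the marked points in $X_k$. Over each, blow up a point of the exceptional divisor, and then repeatedly a point lying on the last two exceptional divisors. The orders of the original maximal ideal along the successive divisors are the Fibonacci numbers. Stop when the order is at least $M$, and call the result $X_{k,M}$. We use the same local model for all $k$.

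\begin{theorem}\label{nonexist}
For some $k$ and $M$, the manifold $X_{k,M}$ has no K\"ahler metric with $\HSC>0$.
\end{theorem}

Assume, to the contrary, that every $X_{k,M}$ has such a metric $\w$. The condition is open and $h^{2,0}=0$, so we may take $[\w]$ rational.

\subsection{The K\"ahler classes}\label{ss:classes}

Write $X=X_{k,M}$. Let $\hX$ be its normalization in the function field of $Y_k$, so that $X=\hX/\Gamma$. The map $\pi:\hX\to Y_k$ is an isomorphism except over the fixed and marked points, which we call \emph{exceptional}. In particular $\hX$ is simply connected. Let $R\subset\hX$ be the preimage of the fixed points. Outside $R$ the map $\hX\to X$ is \'etale, so Lemma \ref{max} applies there. We give $\hX$ the induced length metric.

The pull-back of $[\w]$ is $\pi^*L-E$, where $L$ is a $\Gamma$-invariant toric $\Q$-divisor and $E$ is exceptional. By the negativity lemma $E\geq0$. For a curve $C\subset Y_k$ with strict transform $\widehat C$ we have $L\cdot C>E\cdot\widehat C\geq0$, so $L$ is nef. Scale $\w$ so that the polytope $P_k$ of $L$ is as in Proposition \ref{fans}.

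Over one exceptional point, the divisors $E$ with $-E$ relatively nef form a closed cone which depends only on the local model. Its nonzero members have full support, so their coefficients are mutually comparable. Hence the coefficients are at most a constant times $L\cdot C$, for any curve $C$ through the point. Take for $C$ an orbit closure of a one-parameter subgroup; then $L\cdot C$ is at most the corresponding width of a face of $P_k$. At a fixed point in $D_{n_v}$, the subgroup $n_f$ gives the bound $O(\delta_v)$. At a marked point, the subgroup $n_e$ gives a bound which tends to $0$ as $k\to\infty$, for each $M$.

We may therefore choose $M=M_k\to\infty$ so slowly that all coefficients of $E$ are less than a number $s=s_k\to0$. From now on $o(1)$ refers to $k\to\infty$, and constants are independent of $k$. Small parameters such as $\e$ and $r$ are fixed before $k\to\infty$. We pass to subsequences freely.

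On $T$ we have $\w=dd^c\varphi$ for a smooth $\Gamma$-invariant function $\varphi\leq h_{P_k}(x)+O(1)$, where $x=x(z)=\log|z|^2\in N$. Put $P_k^\circ=(1-\sqrt s)P_k$. For $\mu\in P_k^\circ$, all $\ell_n(\mu)$ exceed $s$. Hence $\pr\mu x-\varphi$ is $\w$-psh on $\hX$ and tends to $-\infty$ along $\hX\setminus T$. The volumes $\int\w^8$ lie between two positive constants.

Let $D\subset X$ be the strict transform of the image of the toric boundary. Put
\[
\eta=\int_D\w^7,\qquad\Lambda=(\diam X)^2.
\]
Then
\begin{equation}\label{eta}
\eta\to0\quad\text{and}\quad\Lambda\to\infty.
\end{equation}
Indeed, $\eta\leq\sum_nL^7\cdot D_n=C\sum_n\operatorname{area}\{\ell_n=0\}/|n|$. The surface area measures of $P_k$ converge weakly to that of $P_*$, which gives no mass to rational directions. So the sum tends to $0$. For the same reason some $|n|$ tend to infinity. The Lelong number of $-\varphi$ along $D_n$ is $h_{P_k}(n)\geq c|n|$, so $\Lambda\to\infty$ by Lemma \ref{vol}(4).

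\subsection{The potentials are asymptotically toric}

Let $d\nu$ be the Haar measure of $T$. The \emph{box} of $x\in N$ is $\{z:|x(z)-x|\leq1\}$. Let $\Phi(x)$ be the mean of $\varphi$ on this box. The function $\Phi$ is invariant and strictly convex, with uniformly bounded gradient and Hessian. The maximum of $\varphi$ on the compact torus over $x$ is convex and uniformly Lipschitz in $x$. So compactness of psh functions and the uniform Skoda theorem give $\alpha>0$ such that
\begin{equation}\label{skoda}
\varphi\leq\Phi+C,\qquad\int_{\rm box}e^{\alpha(\Phi-\varphi)}d\nu\leq C.
\end{equation}
The first inequality holds equally for $\varphi+w$ and its means, for any $\w$-psh $w$.

Call a function \emph{concentrated} if, for some constant $W$ and all $t>0$, it differs from $W$ by at most $t\Lambda$ outside a set of volume $Ce^{-ct}$. By Lemma \ref{vol}(3), $\w$-psh functions on $X$ are concentrated. If $G$ is an invariant convex function on $N$ with bounded gradient, then $-\varphi$ and $cG-\varphi$ are $\w$-psh. So $\varphi$ and $G$ are concentrated, and in particular $\Phi-\varphi$ is.

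Apply this to the sum of the $i$ largest numbers among the $\pr\lambda{\gamma x}$, $\gamma\in\Gamma$, for each $i$ and each $\lambda$ in a basis of $V$. It follows that there is an invariant set $\mathcal H\subset N$ of bounded cardinality with
\begin{equation}\label{H}
\Vol\{\dist(x,\mathcal H)>t\Lambda\}\leq Ce^{-ct}.
\end{equation}

\begin{proposition}\label{entropy}
$\Phi-\varphi=o(\Lambda)$ outside a set of volume $o(1)$.
\end{proposition}

\begin{proof}
Put $F=\log(\w^8/d\nu)$ and $\Ent(w)=\int\log(\w_w^8/d\nu)\,\w_w^8$. We claim that if $w$ is $\w$-psh on $X$, with bounded Laplacian and $0\leq w\leq K$, then
\begin{equation}\label{ent}
\Ent(0)\leq\Ent(w)+C\eta K.
\end{equation}

The form $\bigwedge dz_i/z_i$ descends to $X$. No exceptional point is a toric stratum, so its divisor is $D'-D$ with $D'\geq0$. The Ricci form, normalized to represent $c_1$, is $-dd^cF+[D]-[D']$. The scalar curvature $S$ is positive. Hence $\int S\,\w^8$ and $\int_{D'}\w^7$ are $O(\eta)$.

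Suppose first that $w$ is a smooth K\"ahler potential. Insert this expression for the Ricci form in the Chen--Tian formula for the K-energy $\mathcal M$. We obtain
\[
\mathcal M(w)-\mathcal M(0)=\Ent(w)-\Ent(0)+O(\eta K).
\]
By Berman--Berndtsson \cite[Theorem 1.1 and Lemma 3.5]{BB}, the left side is at least $\int\dot w\,(\bar S-S)\,\w^8$, where $\bar S$ is the mean of $S$ and $\dot w$ is the initial velocity of the weak geodesic from $0$ to $w$. As $|\dot w|\leq K$, this proves \eqref{ent} for smooth $w$. In general, approximate the density of $\w_w^8$ boundedly and almost everywhere by smooth positive densities, and use Yau's theorem. The entropies converge, and the normalized potentials converge uniformly by Ko\l odziej's stability theorem.

Let $g_0=\Phi-\varphi+C\geq0$, which is concentrated around some $W\geq0$. Let $g=g_0+\e_k\sqrt{1+|x|^2}$, with $\e_k\in(0,1)$ so small that $g\leq g_0+1$ outside a set of volume $o(1)$. Then $g\to+\infty$ at the boundary of $T$, and $\w_g^8\leq C\,d\nu$. Apply \eqref{ent} to
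\[
w=P(\min(K,g)),\qquad K=W+\eta^{-1/2}\Lambda+2.
\]
The set $A=\{w<K\}$ contains $\{g<K\}$, so $\Vol A\to1$. We have $\w_w^8=\w^8$ outside $A$ and $\w_w^8\leq C\,d\nu$ on $A$. Thus $\int_AF\,\w^8\leq C+C\eta K$.

Put $G=\alpha g_0-\dist(x,\mathcal H)/\Lambda-8\log\Lambda$. By \eqref{skoda}, $\int_A(G-F)\,\w^8\leq\int e^Gd\nu\leq C$. With \eqref{H}, this gives
\[
\int_Ag_0\,\w^8\leq C\log\Lambda+C\eta W+C\sqrt\eta\,\Lambda.
\]
The left side is at least $cW-C\Lambda$. Hence $W=O(\Lambda)$, and the right side is $o(\Lambda)$ by \eqref{eta}.
\end{proof}

\subsection{The limit map}

\emph{From now on we divide $\w$, $\varphi$, $\Phi$, $x$ and $\mathcal H$ by $\Lambda$.} Thus $\diam X=1$, boxes have width $1/\Lambda$, $\varphi\leq\Phi+o(1)$, and $\Phi$ is still uniformly Lipschitz. We normalize $\Phi(0)=0$, so that $\Phi\geq0$ by invariance.

Join two points of a box by a straight segment in the coordinates $\log z$. By Cauchy--Schwarz and the bound on the Hessian of the unscaled $\Phi$, the mean length of these segments is $O(\Lambda^{-1/2})$. So there is a point $\Psi(x)\in\hX$ whose mean distance to the box of $x$ is $o(1)$. Translating a box along a segment and using Cauchy--Schwarz again, we get
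\begin{equation}\label{length}
d(\Psi(x),\Psi(x'))^2\leq C\pr{x-x'}{\nabla\Phi(x)-\nabla\Phi(x')}+o(1).
\end{equation}
In particular $\Psi$ is continuous and equivariant up to errors $o(1)$.

Let $u$ be the Legendre transform of $\Phi$. Put
\[
f_\mu(x)=\Phi(x)+u(\mu)-\pr\mu x\geq0,\qquad b_\mu=\pr\mu x-u(\mu)-\varphi=(\Phi-\varphi)-f_\mu.
\]
For $\mu\in P_k^\circ$, the function $b_\mu$ is $\w$-psh on $\hX$, and $f_\mu$ vanishes at $\nabla u(\mu)$. We set
\[
\theta(\mu)=\Psi(\nabla u(\mu)).
\]
Note that $b_\mu\geq-o(1)$ at some point within $o(1)$ of $\theta(\mu)$.

\begin{lemma}\label{typical}
Let $\e>0$ be small, let $b$ be $\w$-psh on $\hX$, and suppose $b(q)\geq\sup b-\e$. Then there is $z\in T$ such that, with $x=x(z)$,
\begin{gather*}
b(z)\geq\sup b-C\e,\qquad\Phi(x)-\varphi(z)=o(1),\\
\dist(x,\mathcal H)\leq C\log(1/\e),\qquad d(q,\Gamma\Psi(x))\leq\sqrt\e+o(1).
\end{gather*}
\end{lemma}

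\begin{proof}
Replacing $b$ by the maximum of its translates, we may work on $X$. Let $\sup b=0$, and take $w$ from Lemma \ref{vol}(2) for $B(q,\sqrt\e)$. So $w=-c\e$ outside this ball. By \eqref{weighted}, $\sup(w+tb)\geq-c\e/4$ for a small constant $t$. By Lemma \ref{vol}(3) with $\rho=\e$, and by \eqref{balls}, the set $\{w+tb\geq-c\e/2\}$ has volume at least $\e^{C}$. By \eqref{H} and Proposition \ref{entropy}, it contains a point $z$ with the first three properties.

By \eqref{skoda} for $\varphi+w$, the mean of $w$ on the box of $x$ is at least $-c\e/2-o(1)$. So a third of the box lies over $B(q,\sqrt\e)$. This gives the last property.
\end{proof}

In particular $\sup b_\mu=o(1)$. We tacitly subtract such errors when applying Lemma \ref{max}.

\begin{lemma}\label{cover}
Let $S\subset P_k$ have diameter at most $\e^2$, and let $b$ be $\w$-psh with $b\leq\sup_{\mu\in S}b_\mu+o(1)$. Then, for large $k$, the set $\{b\geq-\e\}$ is covered by $C$ balls of radius $C\e^{1/5}$.
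\end{lemma}

\begin{proof}
By Lemma \ref{typical}, $\sup b\leq o(1)$. Moreover, each point of the set is within $C\sqrt\e$ of some $\Gamma\Psi(x)$, where $f_\mu(x)\leq C\e$ for some $\mu\in S$, and $x$ is within $C\log(1/\e)$ of a point of $\mathcal H$. Let $(x,\mu)$ and $(x',\mu')$ belong to the same point of $\mathcal H$. The identity
\[
f_\mu(x')+f_{\mu'}(x)=f_\mu(x)+f_{\mu'}(x')+\pr{\mu-\mu'}{x-x'}
\]
shows that $f_\mu\leq C\e$ on $[x,x']$. Remove pieces of length $\sqrt\e$ from both ends of this segment. On the rest, if any, the slope of $f_\mu$ is $O(\sqrt\e)$ by convexity. Applying \eqref{length} to each piece gives $d(\Psi(x),\Psi(x'))\leq C\e^{1/5}$.
\end{proof}

Take $S\subset P_k^\circ$ compact and convex, and $b=\max_Sb_\mu$. The set $\{\min_Sf_\mu\leq\e/2\}$ is connected, and its image under $\Psi$ is within $o(1)$ of $\{b\geq-\e\}$. So this image has diameter at most $C\e^{1/5}$. Hence the maps $\theta$ are equicontinuous up to $o(1)$. Together with Lemma \ref{typical}, we also get for $\mu\in P_k^\circ$
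\begin{align}
f_\mu(x)\leq\e&\implies d(\Psi(x),\theta(\mu))\leq C\e^{1/5},\label{loc1}\\
b_\mu(q)\geq-\e&\implies d(q,\Gamma\theta(\mu))\leq C\e^{1/5}.\label{loc2}
\end{align}

To locate points outside $T$ we use sections. Let $l$ be large and divisible, depending on $k$. A section of $l(\pi^*L-E)$ is a Laurent polynomial $\sigma=\sum c_mz^{lm}$ with \emph{exponents} $m\in P_k$, subject to vanishing conditions at the exceptional points. The function
\[
b_\sigma=(l\Lambda)^{-1}\log|\sigma|^2-\varphi
\]
is $\w$-psh. Every $q\in\hX$ has a \emph{peak section}, with $b_\sigma\leq0$ and $b_\sigma(q)=o(1)$ \cite{Tian}. By Cauchy's inequalities, its coefficients satisfy
\begin{equation}\label{cauchy}
(l\Lambda)^{-1}\log|c_m|^2\leq-u(m)+o(1).
\end{equation}

Call a section of $lL$ \emph{negligible} at an exceptional point if its vanishing order there exceeds $l$ times the largest coefficient of $E$ over that point. Adding it to $\sigma$ changes neither the vanishing conditions at that point nor the values of $b_\sigma$ over it. The monomial $z^{lm}$ vanishes to order $l\ell_n(m)$ along $D_n$.

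Let $q\in R$ lie over $D_{n_v}$. In a peak section at $q$, keep only the terms with $\ell_{n_v}(m)\leq k\delta_v$. The discarded terms are negligible at the fixed points in $D_{n_v}$. By Proposition \ref{fans}(d), the remaining terms are negligible at all other exceptional points. We obtain a section $\sigma$ satisfying \eqref{cauchy} such that
\begin{equation}\label{ram}
b_\sigma(q)=o(1),\qquad\text{all exponents of $\sigma$ are within $o(1)$ of $v$.}
\end{equation}
By Lemma \ref{cover}, $R$ is covered by a bounded number of balls of radius $o(1)$.

By \eqref{balls}, the spaces $\hX$ converge equivariantly, in the Gromov--Hausdorff sense, to a compact space $Z$. The sets $R$ converge to a \emph{finite} invariant set $R_\infty$. The maps $\theta$ converge to a continuous equivariant map
\[
\theta_\infty:P_*\longrightarrow Z.
\]
We call the fibres of $\theta_\infty$ \emph{classes}.

\begin{proposition}\label{classes}
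Every class is convex and has empty interior.
\end{proposition}

\begin{proof}
Let both ends of a segment be mapped to $o\in Z$, and let $\mu$ be a point of the segment with $\theta_\infty(\mu)\neq o$. Approximate the segment by segments in $P_k^\circ$, and $o$ by points $o_k\in\hX$. Take $r$ small, so that $\theta_\infty(\mu)\notin B(o,3r)$ and $R_\infty\cap B(o,3r)\subset\{o\}$. Let $\Omega$ be the component of $\hX\setminus\bar B(o_k,r)$ containing $\theta(\mu)$. A simply connected Peano continuum is unicoherent, so $\partial\Omega$ is connected. Its distance from $R$ is at least $r-o(1)$.

On either side of $\mu$ there are points $\mu',\mu''$ of the segment such that $\theta(\mu')$ and $\theta(\mu'')$ are within $o(1)$ of $\partial\Omega$. By doubling, they are joined by a chain of boundedly many balls of radius $r/10$ centred on $\partial\Omega$. Apply Lemma \ref{max}(1) along the chain, and once more with $\rho=r^3$. We find a point within $r^3$ of $\theta(\mu'')$ at which $b_{\mu'}\geq-Cr^2\log(1/r)$.

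Now apply Lemma \ref{max}(3) on $\hX\setminus R$ to $b_{\mu''}$ and $r^4b_{\mu'}$, with radius $Cr^3\sqrt{\log(1/r)}$. The compactness hypothesis holds by \eqref{loc2}, since $(r^6\log(1/r))^{1/5}\ll r$. We obtain a point $q$ with $b_{\mu'}(q),b_{\mu''}(q)\geq-r$. As $b_\mu(q)$ is concave in $\mu$, also $b_\mu(q)\geq-r$. By \eqref{loc2} for $\mu$ and $\mu''$, we get $d(\theta_\infty(\mu),\Gamma o)\leq Cr^{1/5}$. Let $r\to0$. The whole segment is mapped into the finite set $\Gamma o$, hence to $o$.

Suppose that the class of $o$ contains a closed ball $S$ interior to $P_*$. Put $g=\max_{\mu\in S}(\pr\mu x-u(\mu))$. The measure $(dd^cg)^8$ is carried by $\{g=\Phi\}$, and its mass is at least a fixed fraction of $\int\w^8$. By \eqref{skoda} it is carried by $U=\{\varphi<g+C/\Lambda\}$, which is relatively compact in $T$. The comparison principle gives $\Vol U\geq c>0$. But $U$ lies within $o(1)$ of $\Gamma o_k$ by \eqref{loc2}. This contradicts \eqref{balls}.
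\end{proof}

\subsection{The limit potential}

\begin{lemma}\label{centre}
Lemma \ref{typical} holds with $\mathcal H=\{0\}$.
\end{lemma}

\begin{proof}
The class of $0$ is invariant, convex and without interior. So it lies in an invariant subspace $V'$ of codimension at least $2$. Let $U$ be a small ball around $0$ with $V'$ removed. Then $U$ is connected and invariant, and $\theta_\infty(U)$ avoids $R_\infty$.

For $\mu,\mu'$ near a point of $U$, Lemma \ref{max}(3) and \eqref{loc2} give $\sup(b_\mu+b_{\mu'})\geq-1$. Since $b_{(\mu+\mu')/2}\leq o(1)$, this implies
\[
u(\mu)+u(\mu')-2u\bigl(\tfrac{\mu+\mu'}2\bigr)\leq1+o(1).
\]
So the oscillation of $\nabla u$ is bounded on compact subsets of $U$, uniformly in $k$. The sum of $\nabla u$ over a $\Gamma$-orbit is zero, so $\nabla u$ itself is bounded on these sets. As $u(0)=0$, convexity shows that $u$ is uniformly bounded near $0$. Hence $\Phi\geq c|x|-C$.

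Finally, $b_0=-\varphi$ has supremum $o(1)$. By Lemma \ref{vol}(3) and Proposition \ref{entropy}, $\Vol\{|x|>t\}\leq Ce^{-ct}+o(1)$. This can replace \eqref{H} in the proof of Lemma \ref{typical}.
\end{proof}

We now write $\Phi_k,\Psi_k,u_k$ for the objects above. The symbols $\Phi,\Psi$ denote their locally uniform limits, and $u,f_\mu$ are defined from this $\Phi$. We write $\theta$ for $\theta_\infty$. Clearly
\begin{equation}\label{lsc}
\liminf u_k(m_k)\geq u(m)\quad\text{whenever }m_k\to m.
\end{equation}
By Lemmas \ref{typical} and \ref{centre} applied to $b_\mu$, the supremum defining $u_k(\mu)$ is attained up to $C\e$ in $\{|x|\leq C\log(1/\e)\}$. Hence $u_k\to u$ in the interior of $P_*$, and $u$ is bounded on $P_*$. A bounded lower semicontinuous convex function on a polytope is continuous \cite[Theorem 10.2]{Roc}, so $u$ is continuous. By continuity, \eqref{loc1} holds in the limit for all $\mu\in P_*$.

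The same two lemmas give the following principle.

\begin{lemma}\label{principle}
Let $b$ be $\w$-psh with $b\leq(\Phi_k-\varphi)-G(x)+o(1)$, uniformly for bounded $x$, where $G$ is a fixed function on $N$. Then $\limsup_k\sup b\leq-\inf G$. If $G=f_\mu$ and $b(q_k)\to0$, then $q_k$ accumulates only on $\Gamma\theta(\mu)$. \qed
\end{lemma}

By \eqref{ram}, $R_\infty$ is contained in the image of the vertices of $P_*$.

For $0<t\leq1$ define the continuous function
\[
\operatorname{gap}_t(\mu,\mu')=\inf_x(f_\mu+tf_{\mu'})=u(\mu)+tu(\mu')-(1+t)\,u\Bigl(\frac{\mu+t\mu'}{1+t}\Bigr).
\]
We have the following three relations between $u$ and $\theta$.
\begin{enumerate}
\item[(A)] If $u$ is affine on a segment, the segment lies in one class. This follows from \eqref{loc1}.
\item[(B)] Let $g$ be the restriction of $u$ to an affinely parametrized segment. The images of the points with parameters $\alpha<\beta$ are at squared distance at most $C(\beta-\alpha)\bigl(g'(\beta-)-g'(\alpha+)\bigr)$. This follows from \eqref{length}, the convergence of convex functions, and the continuity of $u$ and $\theta$.
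\item[(C)] $\min_\gamma\operatorname{gap}_t(\mu,\gamma\mu')\leq Ct\log(2/t)\,d(\theta(\mu),\theta(\mu'))^2$. For interior points, apply \eqref{weighted} on $X$ to the maxima of the translates of $b_\mu$ and of $b_{\mu'}$, and use Lemma \ref{principle}. The general case follows by continuity.
\end{enumerate}

\begin{proposition}\label{point}
There are a main edge $e$ and a relative interior point $\mu\in e$, minimizing $u$ on $e$, whose class is $\{\mu\}$.
\end{proposition}

\begin{proof}
Call a point \emph{central} if it is in the class of $0$. The two ends of a main edge are $\Gamma$-equivalent, so $u$ has a minimum on it at a relative interior point. If these minima were central for all four triangles, the class of $0$ would have interior. So there is a non-central minimum $\mu$ on an edge $e$ of some triangle $\Delta=P_*\cap V_j$.

Let $\mu_0\in\Delta$ be any non-central point. No $\gamma\notin\Gamma_j$ fixes $\theta(\mu_0)$, since an invariant convex class contains $0$. Suppose $\mu',\mu''\in\Delta$ have images close to $\theta(\mu_0)$. By \eqref{loc1}, $\operatorname{gap}_t(\mu',\gamma\mu'')\geq ct$ for $\gamma\notin\Gamma_j$. Writing $d=d(\theta(\mu'),\theta(\mu''))$, we deduce from (C) that
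\begin{equation}\label{gap}
\operatorname{gap}_t(\mu',\mu'')\leq Ct\log(2/t)\,d^2,\quad\text{provided $\log(2/t)\,d^2$ is small.}
\end{equation}
Let $g$ be the restriction of $u$ to a segment in $\Delta$ having $\mu_0$ as an interior point, with parameter $0$.

\emph{Claim 1: $g$ is differentiable at $0$.} By (B), the images of $\pm\tau$ are at distance $o(\sqrt\tau)$ from that of $0$. So \eqref{gap} with $t=1$ gives $g(\tau)+g(-\tau)-2g(0)=o(\tau)$.

\emph{Claim 2: if $g$ is affine on $[-\tau_0,0]$, then it is affine near $0$.} Otherwise, subtract an affine function so that $g=0$ on $[-\tau_0,0]$ and $g>0$ to the right of $0$. Let $d(\tau)$ be the distance between the images of $0$ and $\tau$. By (A), and by \eqref{gap} for the points $\tau,-\tau_0$ with $t=\tau/\tau_0$,
\[
g(\tau)\leq C\tau\log(1/\tau)\,d(\tau)^2\quad\text{for small }\tau>0.
\]
By Claim 1, $g$ is $C^1$ near $0$. Choose $\tau_i\downarrow0$ with $g'(\tau_i)=2^{-i}$, and put $\rho_i=\tau_i-\tau_{i+1}$. There are infinitely many $I$ with $\rho_I=\max_{i\geq I}\rho_i$. For these, (B) gives
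\[
d(\tau_I)^2\leq C\Bigl(\sum_{i\geq I}\sqrt{2^{-i}\rho_i}\Bigr)^2\leq C2^{-I}\rho_I\leq Cg(\tau_I).
\]
The two inequalities contradict each other for large $I$.

Now suppose that the class of $\mu$ contains another point $\mu'\in\Delta$. By \eqref{gap}, $u$ is affine on $[\mu,\mu']$. By (A) and Claim 2, it is affine on the whole chord of $\Delta$ through these points. The chord is not $e$, for then an element outside $\Gamma_j$ would fix $\theta(\mu)$. So the chord starts at $\mu$ and ends on $\partial\Delta$, where $u\geq u(\mu)$ by invariance.

On the other hand, the derivative of $u$ at $\mu$ along $e$ vanishes, by Claim 1. The directional derivative of $u|_\Delta$ at $\mu$ is subadditive, so it depends only on the component transverse to $e$. In the direction $-\mu$ it is at most $u(0)-u(\mu)$. This number is negative by (A), because $0$ minimizes $u$ and $\mu$ is non-central. So $u$ decreases strictly along the chord, a contradiction.

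Thus the class of $\mu$ meets $V_j$ only in $\mu$. It is convex and $\Gamma_j$-invariant, so averaging shows that its projection to $V_j$ is $\{\mu\}$. The only point of $P_*$ which projects to $\mu\in\partial\Delta$ is $\mu$ itself.
\end{proof}

\subsection{Completion of the proof}

Fix $e$ and $\mu$ as in Proposition \ref{point}, and put $\lambda=\lambda_e$. Note that $\theta(\mu)\notin R_\infty$. Choose $\delta>0$ so that $U=B(\mu,3\delta)$ is as in Proposition \ref{fans}(c) and $\bar U$ misses the other main edges. Monomials with exponent in $U$ are negligible at all exceptional points, except possibly the three marked points of $e$.

We need a way to move exponents along $e$. Let $\sigma$ be a Laurent polynomial with exponents in $P_k$, and let $a\in e\cap U$. Keep the terms with $\ell_n(m)\leq s$ for one of the three marked rays of $e$. Their exponents are within $o(1)$ of $e$. Group them into strings parallel to $\lambda$. Reduce each string modulo
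\[
(z^{3\lambda}-1)^\iota,\qquad\iota=\lfloor sl\rfloor+1,
\]
writing the remainder in the $3\iota$ consecutive monomials of the string nearest to $a$. Call the result $\red_a\sigma$. It has three properties.
\begin{itemize}
\item Its exponents are within $o(1)$ of $a$, and lie in $P_k$ by Proposition \ref{fans}(c).
\item $\sigma-\red_a\sigma$ is negligible at the marked points of $e$.
\item By binomial expansion, its coefficients are at most $C^l$ times the largest coefficient kept. As $\Lambda\to\infty$, this factor contributes only $o(1)$ to $(l\Lambda)^{-1}\log|c_m|^2$.
\end{itemize}

\begin{lemma}\label{locp}
There are points $p_k\in\hX$, lying on last exceptional divisors over marked points, with $p_k\to\theta(\mu)$.
\end{lemma}

\begin{proof}
Take such a point $p_k$ over a marked point of $e$, and a peak section $\sigma$ at $p_k$. Then $\sigma'=\red_\mu\sigma$ is a section with $b_{\sigma'}(p_k)=o(1)$. Since $\mu$ minimizes $u$ on $e$, \eqref{cauchy} and \eqref{lsc} show that Lemma \ref{principle} applies to $b_{\sigma'}$ with $G=f_\mu$. So $p_k$ accumulates on $\Gamma\theta(\mu)$, and we replace it by a translate.
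\end{proof}

\begin{lemma}\label{bounded}
There are $r>0$ and $C_1$ such that $|\pr\lambda x|\leq C_1$ on $B(p_k,r)\cap T$ for large $k$.
\end{lemma}

\begin{proof}
Let $q\in B(p_k,r)\cap T$, and let $\sigma$ be a peak section at $q$. Let $\sigma_1$ be the sum of its terms with $|m-\mu|\geq\delta$. Of the two points of $e$ at distance $\delta$ from $\mu$, let $a$ be one with the smaller value of $u$. Then $\sigma'=\sigma_1-\red_a\sigma_1$ is a section. By convexity, $a$ minimizes $u$ on $\{m\in e:|m-\mu|\geq\delta\}$. Hence Lemma \ref{principle} applies to $b_{\sigma'}$ with
\[
G=\min\{f_m: m\in P_*,\ |m-\mu|\geq\delta\}.
\]
In particular $b_{\sigma'}\leq o(1)$.

The class of $\mu$ is a point. By (A) and compactness, there is $c_1>0$ such that $\inf(f_{\mu'}+G)\geq c_1$ for all $\mu'$ near $\mu$. Take such a $\mu'$ in the interior of $P_*$, with $d(\theta(\mu'),\theta(\mu))<r$. Then $\sup(b_{\mu'}+b_{\sigma'})\leq-c_1+o(1)$.

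If $b_{\sigma'}(q)\geq-r^2$, Lemma \ref{max}(3) would bound this supremum below by $-Cr^2$. That lemma applies for small $r$, by \eqref{loc2} and $\theta(\mu)\notin R_\infty$. So we may fix $r$ so small that $b_{\sigma'}(q)<-r^2$.

Consequently the section $\sigma''=\sigma-\sigma'$ satisfies $b_{\sigma''}(q)\geq-o(1)$. Its exponents are within $\delta+o(1)$ of $\mu$. Put $i=\lfloor\delta l/|\lambda|\rfloor$. By Proposition \ref{fans}(c), and because $z^\lambda$ is a unit at the marked points of $e$, both $z^{\pm i\lambda}\sigma''$ are sections. By \eqref{cauchy} and $u_k\geq0$, Lemma \ref{principle} applies to them with $G=-\max_{P_*}u$. Evaluating at $q$ gives
\[
\frac il\,|\pr\lambda{x(q)}|\leq\max_{P_*}u+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonexist}]
Shrink $r$ so that $B(p_k,r)$ avoids $R$. By Lemma \ref{bounded}, $z^\lambda$ has no zeros or poles on this ball. On its universal cover, the function
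\[
g=\Lambda^{-1}\bigl(\log z^\lambda-\log z^\lambda(p_k)\bigr)
\]
is holomorphic, with $|\operatorname{Re}g|\leq C_1$. The marked point $\pi(p_k)$ lies on only one toric divisor, so $z^\lambda$ is a unit there. Hence $g$ vanishes to order at least $M_k$ at a lift of $p_k$.

Apply Lemma \ref{max}(2) to $\tan(\pi g/4C_1)$ on the ball of radius $r/2$ about this lift. On the ball of radius $r/4$ its modulus is at most $2^{-M_k}$. So the oscillation of $\pr\lambda x$ on $B(p_k,r/4)$ tends to zero.

For all interior points $\mu'$ of $P_*$ near $\mu$, this ball meets the box of $\nabla u_k(\mu')$ when $k$ is large. So $\pr\lambda{\nabla u_k(\mu')}$ is asymptotically independent of $\mu'$. Thus $u$ is affine in the direction $\lambda$ near $\mu$, and by continuity this also holds on $e$. By (A), the class of $\mu$ contains a segment. This contradicts Proposition \ref{point}.
\end{proof}

\subsection{Proof of main results}

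\begin{proof}[Proof of Theorem \ref{main2}]
Take $k$ and $M$ from Theorem \ref{nonexist}, and let $X_0=X_k$. It is rational by Section \ref{ss:group} and has $\HSC>0$ by Theorem \ref{exist}. Its iterated point blow-up $X_{k,M}$ has no such metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
In the sequence of point blow-ups leading from $X_k$ to $X_{k,M}$, let $X$ be the last manifold which admits a K\"ahler metric with $\HSC>0$, and let $p$ be the next centre. This proves Theorem \ref{main}. The manifold $\operatorname{Bl}_pX$ is rational, and it has a K\"ahler metric of positive scalar curvature by \cite{Hit}.
\end{proof}

\end{document}
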